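\documentclass[12pt]{article}
\usepackage{a4}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathbb{E}}

\title{Near-optimal Beck-type bounds for perpendicular bisectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove two lower bounds for the number of distinct perpendicular bisectors determined by a set $P$ of $n$ points in $\mathbb{R}^2$. The first says that either a single line or circle contains half of $P$, or there are at least $n^2e^{-C\sqrt{\log n}}$ bisectors, where $C$ is an absolute constant. This establishes a conjecture of Lund, Sheffer and de Zeeuw up to a factor of $n^{o(1)}$. Earlier bounds had exponent at most $8/5$.

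The second says that if every line and every circle misses at least $m$ points of $P$ then there are at least $mne^{-C\sqrt{\log n}}$ bisectors. This is sharp up to a factor of $n^{o(1)}$ for every $m\geq 1$.
\end{abstract}

\section{Introduction}

This paper is about the set $\B(P)$ of lines that occur as the perpendicular bisector of two distinct points from a finite set $P\subseteq\mathbb{R}^2$.

The notations $X\ll Y$, $Y\gg X$ and $X=O(Y)$ each say that $|X|$ is at most an absolute constant times $Y$. We put $t^+=\max\{t,0\}$, and $\E$ denotes an average.

\subsection{A Beck-type theorem for bisectors}

Beck \cite{beck} showed that $n$ points in the plane span $\gg n^2$ lines unless a positive proportion of them are collinear. For bisectors, circles are a second obstruction, since a regular $n$-gon has only $n$ of them. Lund, Sheffer and de Zeeuw \cite{LSZ} conjectured that there is no third. In the form recorded in \cite{lund}, their conjecture is that either some line or circle contains $n/2$ points of $P$, or $|\B(P)|\gg n^2$.

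Earlier work proceeds by counting quadruples $(a,b,a',b')$ in which $a,b$ and $a',b'$ have the same bisector. If no line or circle contains more than $M$ points, this gives a lower bound of order $\min\{M^{-2/5}n^{8/5-o(1)},\,n^2/M\}$ \cite{LSZ}. Under the hypothesis of the conjecture, Lund \cite{lund} obtained $n^{52/35-o(1)}$. Lund and Petridis \cite{LP} gave a further estimate for the number of quadruples, whose main term corresponds to $n^{3/2-o(1)}$ bisectors. As far as we are aware, no exponent above $8/5$ was known even when $M$ is a large constant.

We obtain the conjectured exponent:

\begin{theorem}\label{theorem:beck}
There is an absolute constant $C$ such that every set $P$ of $n\geq 2$ points in $\mathbb{R}^2$ satisfies at least one of the following:
\begin{enumerate}
\item Some line or circle contains at least $n/2$ points of $P$.
\item $|\B(P)|\geq n^2e^{-C\sqrt{\log n}}$.
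\end{enumerate}
\end{theorem}

We do not remove the factor $e^{-C\sqrt{\log n}}$, so the conjecture with a constant in its place remains open.

\subsection{Sets with a rich line or circle}

One can also ask what happens when only a few points lie off the richest line or circle. A regular $(n-m)$-gon together with $m\geq1$ further points has $O(mn)$ bisectors. We show that this is close to the minimum:

\begin{theorem}\label{theorem:general}
There is an absolute constant $C$ such that if $P$ is a set of $n\geq2$ points in $\mathbb{R}^2$, and every line and every circle misses at least $m$ points of $P$, then $|\B(P)|\geq mne^{-C\sqrt{\log n}}$.
\end{theorem}

\subsection{Structure of the paper}

Our set-up resembles the one used by Jones \cite{jones}, following Bourgain, Katz and Tao \cite{BKT}, to prove a Beck-type theorem over $\mathbb{F}_p$. One refines the point set, takes two pencils of lines supporting it as coordinates, and reads the geometric hypothesis as a statement about differences and ratios on part of a Cartesian product. Our pencils are those through the two circular points at infinity. The bisector of two points then becomes the other diagonal of the grid rectangle that they span. One step in Section \ref{section:grid} also uses the pencils at two points of the set, as in \cite{jones}.

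Where \cite{jones} applies a sum-product estimate, we apply the product formula in a number field. This part of the strategy comes from OpenAI's proof of the weak pinned distance conjecture \cite{openai}, which uses the same two coordinates, groups points by closeness at every place, and compares a large fibre with the whole set by a variance estimate. That estimate is a relative of Gallagher's larger sieve \cite{gallagher}.

Two further difficulties arise for bisectors. A squared distance is a product of two coordinate differences, whereas the slope of a bisector is a ratio, in which the two may cancel. Also, a small subset of $P$ may lie on a circle, where there really can be few bisectors. We deal with both by carrying one polynomial partition through the whole argument, so that none of the subsets we pass to is concentrated on a curve of low degree.

Section \ref{section:refine} sets up the partition and states the refinement step that will be iterated. Section \ref{section:grid} passes to the grid and chooses coordinates of controlled height. Section \ref{section:bounding} estimates how often pairs of points are close in one or both coordinates. Section \ref{section:proofs} proves the refinement step and deduces the theorems.

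\section{Refining the point set}\label{section:refine}

Let $P$, $n$ and $m$ be as in Theorem \ref{theorem:general}. By adjusting $C$ we may take $n$ to be larger than any given absolute constant. We may also assume that the points have algebraic coordinates. Indeed, equality of points, equality of bisectors, and four points lying on a line or circle are polynomial conditions over $\mathbb{Q}$. By Tarski's transfer principle, any pattern of these conditions and their negations that occurs over $\mathbb{R}$ also occurs over the real algebraic numbers.

Fix a parameter $\delta$, the reciprocal of an integer, with
$$n^{-1/100}\leq\delta\leq 1/\log n,$$
and put $T=\delta^{-32}$. Implied constants never depend on $\delta$. A \emph{curve of degree at most $d$} is the zero set of a nonzero polynomial of degree at most $d$. Our first refinement is as follows.

\begin{proposition}\label{theorem:refine1}
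Either $|\B(P)|\gg\delta^{64}mn$, or there is a set $Q\subseteq P$ with $|Q|\geq n/2$ and a partition of $Q$ into cells of $O(\delta^{32}n)$ points each, such that every curve of degree at most $2/\delta$ meets $O(\delta^{-17})$ cells.
\end{proposition}

When the second alternative holds we fix $Q$ and its cells, and measure subsets of $Q$ in the following way.

\begin{definition}
Let $A\subseteq Q$. Write $\mu_A(l)$ for the number of ordered pairs of distinct points of $A$ with bisector $l$, and $N(A)$ for the number of ordered pairs of distinct points of $A$ that share a cell. The \textbf{cost} of $A$ is
$$c(A)=\sum_l\min\{\mu_A(l),T\}+\delta^{-24}N(A).$$
If $|A|\geq2$ we put $\eta(A)=c(A)/\big(|A|(|A|-1)\big)$. A line $l$, and any pair in $A$ with bisector $l$, is \textbf{rich} if $\mu_A(l)\geq T$.
\end{definition}

Note that the proportion of pairs that are not rich is at most $\eta(A)$, and that passing to a subset cannot increase the cost. Our second refinement shrinks a set by a large factor while increasing $\eta$ only slightly.

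\begin{proposition}\label{theorem:refine2}
There are absolute constants $\eta_0>0$ and $C_1\geq1$ such that every $A\subseteq Q$ with $|A|\geq 2$ and $\eta(A)\leq\eta_0$ has a subset $S$ with
$$2\leq|S|\leq\delta|A|\qquad\text{and}\qquad\eta(S)\leq C_1(\eta(A)+\delta).$$
\end{proposition}

Proposition \ref{theorem:refine2} is proved in Section \ref{section:proofs}. Here we give two lemmata and prove Proposition \ref{theorem:refine1}.

\subsection{Lemmata}

The first lemma explains the second term in the cost.

\begin{lemma}\label{theorem:spread}
If $\eta(A)<1$ then $|A|>T$, and every curve of degree at most $2/\delta$ contains at most $\delta^3|A|$ points of $A$.
\end{lemma}

\begin{proof}
Since $\sum_l\mu_A(l)=|A|(|A|-1)$, some $l$ has $T<\mu_A(l)\leq|A|$. Suppose that a curve of degree at most $2/\delta$ contains $k$ points of $A$. They lie in $O(\delta^{-17})$ cells, so Cauchy-Schwarz gives
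$$\delta^{17}k^2\ll N(A)+|A|\leq2\delta^{24}|A|^2.$$
Thus $k\ll\delta^{7/2}|A|$, which suffices as $\delta$ is small.
\end{proof}

The second handles rich lines and circles, by the argument used for this purpose in \cite{lund}.

\begin{lemma}\label{theorem:circle}
If a line or circle $\Gamma$ contains $k\geq2$ points of $P$ then $|\B(P)|\gg k\min\{k,m\}$.
\end{lemma}

\begin{proof}
Choose $q=\min\{m,\lfloor k/2\rfloor\}$ points of $P\setminus\Gamma$. Each forms $k$ distinct bisectors with the points of $P\cap\Gamma$. If $l$ arises in this way from two chosen points, then the reflection of $\Gamma$ in $l$ contains both of them, and in particular differs from $\Gamma$. If $\Gamma$ is a circle there are at most two possible images, and each determines $l$. If $\Gamma$ is a line there is one possible image, which leaves at most two choices of $l$. So $|\B(P)|\geq qk-2\binom q2\geq qk/2$.
\end{proof}

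\subsection{Proof of Proposition \ref{theorem:refine1}}

Put $R=\delta^{-16}$. The polynomial partitioning theorem of Guth and Katz \cite{GK} provides a curve $Z$ of degree at most $R$ such that each connected component of $\mathbb{R}^2\setminus Z$ contains $O(n/R^2)$ points of $P$. It is a standard consequence of the theorems of B\'ezout and Harnack that a curve of degree at most $d\leq R$ meets $O(dR)$ of these components. So if $|P\setminus Z|\geq n/2$ we may take $Q=P\setminus Z$.

Otherwise some irreducible real polynomial of degree at most $R$ vanishes at $k\geq n/(2R)$ points of $P$. Its zero set $\Gamma$ is infinite, because $k>R^2$. If $\Gamma$ is a line or circle then Lemma \ref{theorem:circle} gives $|\B(P)|\gg mn/R^2$.

If not, then $\Gamma$ is preserved by at most $4R$ isometries, by a lemma of Pach and de Zeeuw \cite{PZ}. Each axis of symmetry is the bisector of at most $k$ ordered pairs from $P\cap\Gamma$. Any other line is the bisector of at most $R^2$ such pairs, by B\'ezout's theorem applied to $\Gamma$ and its reflection. Hence
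$$|\B(P)|\geq\frac{k(k-1)-4Rk}{R^2}\gg\frac{n^2}{R^4}\geq\delta^{64}mn.$$
\qed

\section{Interpretation as lines in a grid}\label{section:grid}

Give the point $p=(p_1,p_2)$ the coordinates $x_p=p_1+ip_2$ and $y_p=p_1-ip_2$. These label the lines through $p$ in the pencils centred at the two circular points. Distinct points of $P$ differ in both coordinates, so for $a\neq b$ we may define the nonzero number
$$\sigma(a,b)=\frac{x_a-x_b}{y_a-y_b}.$$

The bisector $l$ of $a$ and $b$ has equation $(x-x_a)(y-y_a)=(x-x_b)(y-y_b)$. It is therefore the line through the grid points $(x_a,y_b)$ and $(x_b,y_a)$. Writing it as $x=\alpha_ly+\beta_l$, we see that every pair $(a,b)$ with bisector $l$ satisfies
\begin{equation}\label{eq:line}
x_a=\alpha_ly_b+\beta_l,\qquad\alpha_l=-\sigma(a,b).
\end{equation}
In particular, any two pairs $(a,b)$ and $(a',b')$ with bisector $l$ satisfy
\begin{equation}\label{eq:ratio}
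x_a-x_{a'}=\alpha_l(y_b-y_{b'}).
\end{equation}

We allow ourselves to interchange $x$ and $y$, and to apply to each of them its own invertible affine map with algebraic coefficients. We call the result a \emph{coordinate system}. Equations (\ref{eq:line}) and (\ref{eq:ratio}) hold in every coordinate system, with suitable $\alpha_l$ and $\beta_l$. Lemma \ref{theorem:spread} applies to curves defined by complex polynomials in $x,y$, as one sees by returning to $p_1,p_2$ and taking a real or imaginary part.

Let $h$ be the absolute logarithmic Weil height, and put $h(p)=h(x_p)+h(y_p)$. We use the standard facts \cite{BG} that $h(1/\xi)=h(\xi)$, that $h(\xi\xi')\leq h(\xi)+h(\xi')$, and that $h(\xi+\xi')\leq h(\xi)+h(\xi')+\log2$. Also, the roots of a nonzero polynomial of bounded degree have height $O(1+H)$ when its coefficients have height at most $H$.

This section shows that we can make the slopes of the bisectors comparable in height to the points themselves.

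\begin{proposition}\label{theorem:normalise}
If $\eta(A)\leq1/100$ then there are a set $A_1\subseteq A$ with $|A_1|\geq|A|/2$, a coordinate system and a number $H\geq1$ such that
\begin{enumerate}
\item $h(p)\leq H$ for all $p\in A_1$.
\item $\E_{a\neq b\in A_1}\,h(\kappa\sigma(a,b))\gg H$ for every nonzero algebraic $\kappa$.
\end{enumerate}
\end{proposition}

The proof needs one result from Diophantine geometry. Bombieri and Zannier \cite{BZ} bound the number of points of small height on a subvariety of a torus, outside the positive-dimensional torus cosets that it contains, in terms of the dimension of the torus and the degrees of the defining equations alone. For a hyperplane, every point of such a coset has a vanishing subsum, and so we have the following.

\begin{lemma}[Bombieri-Zannier]\label{theorem:BZ}
There is an absolute $\gamma>0$ such that, for $k\leq5$ and nonzero algebraic $c_1,\dots,c_k$, the equation $c_1u_1+\dots+c_ku_k=1$ has $O(1)$ solutions in algebraic numbers of height at most $\gamma$ for which no nonempty subsum on the left vanishes.
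\end{lemma}

\subsection{Proof of Proposition \ref{theorem:normalise}}

Let $H_0$ be the least positive integer such that, in some coordinate system, at least $|A|/8$ points of $A$ have height at most $H_0$. Fix such a system and let $A_0$ be the set of these points. Put $H=C_2H_0$ for a large absolute constant $C_2$. Call a point \emph{high} if its height exceeds $H$, and let $A_1$ be the set of points of $A$ that are not high.

\medskip
\noindent\emph{The size of $A_1$.} For distinct $b,c\in A_0$ and $\lambda\neq0$, the curve
\begin{equation}\label{eq:mobius}
(x-x_c)(y-y_b)=\lambda(x-x_b)(y-y_c)
\end{equation}
is the graph of a M\"obius map and passes through $b$ and $c$. Call it \emph{low} if $h(\lambda)\leq6H_0$. If a point lies on two distinct low curves then its $x$-coordinate is a root of a nonzero polynomial of degree at most two with coefficients of height $O(H_0)$, and so the point has height $O(H_0)$. For $C_2$ large, a high point $a$ therefore lies on at most one low curve. Denote this curve by $\Gamma_a$, taking $\Gamma_a$ to be empty if there is none.

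Suppose that at least half of the points of $A$ are high. Let $G$ be the set of rich pairs $(a,b)$ with $a$ high and $b\in A_0\setminus\Gamma_a$. By Lemma \ref{theorem:spread},
$$|G|\geq\tfrac12\left(\tfrac18-\delta^3\right)|A|^2-\tfrac1{100}|A|^2\gg|A|^2.$$
There are at most $|A|^2/T$ rich lines. By Cauchy-Schwarz there are therefore $\gg T|A|^2$ quadruples $(a,b,a',b')$ such that $(a,b)$ and $(a',b')$ lie in $G$ and have the same bisector.

We now bound the number of these quadruples from above. The point $b'$ is determined by $a,b,a'$, so at most $|A|^2$ of them have $a=a'$. Suppose that $a\neq a'$ and that both $(a,b,a',b')$ and $(a,c,a',c')$ occur, with $b\neq c$. By (\ref{eq:line}) and (\ref{eq:ratio}), the number
$$\lambda=\frac{\sigma(a,c)}{\sigma(a,b)}=\frac{y_b-y_{b'}}{y_c-y_{c'}}$$
has height at most $6H_0$. The corresponding curve (\ref{eq:mobius}) is low and contains both $a$ and $b$, contrary to $b\notin\Gamma_a$. So there are at most $2|A|^2$ quadruples in all. As $T$ is large this is a contradiction, and $|A_1|\geq|A|/2$.

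\medskip
\noindent\emph{The height of the slopes.} Let $s$ be the average in the second assertion. It suffices to prove that $H_0\ll1+s$ and that $s\gg1$. For these two estimates we are free to change the coordinate system, and after rescaling $x$ we may take $\kappa=1$. We count $h(\sigma(a,a))$ as zero.

At least half of the points $b\in A_1$ satisfy $\E_{a\in A_1}h(\sigma(a,b))\leq2s$. By Markov's inequality we can choose three distinct such points $b_1,b_2,b_3$ with $h(\sigma(b_1,b_2))\leq8s$. Write $\sigma_j=\sigma(a,b_j)$, and let $A_2$ be the set of $a\in A_1$ with
$$h(\sigma_1)+h(\sigma_2)+h(\sigma_3)\leq12s.$$
Then $|A_2|\geq|A_1|/2\geq|A|/4$.

A translation and a common dilation of $x$ and $y$ leave $\sigma$ unchanged, so we may put $b_1$ at $(0,0)$ and $b_2$ at $(\sigma(b_1,b_2),1)$. A point $a\in A_2$ off the line $b_1b_2$ is determined by the pencils at $b_1$ and $b_2$, through
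$$y_a=\frac{\sigma(b_1,b_2)-\sigma_2}{\sigma_1-\sigma_2},\qquad x_a=\sigma_1y_a.$$
It therefore has height $O(1+s)$. By Lemma \ref{theorem:spread} there are at least $|A|/8$ such points, and the minimality of $H_0$ gives $H_0\ll1+s$.

Finally, suppose that $12s\leq\gamma$. We use the third pencil as in the work of Bhowmick, Roche-Newton and Warren on angles \cite{BRW}. Write $b_j=(x_j,y_j)$. For $a\in A_2\setminus\{b_1,b_2,b_3\}$, the concurrency of the three lines $ab_j$ gives
\begin{align*}
&(x_3-x_2)\sigma_1+(x_1-x_3)\sigma_2+(x_2-x_1)\sigma_3\\
&\qquad+(y_2-y_1)\sigma_1\sigma_2+(y_3-y_2)\sigma_2\sigma_3+(y_1-y_3)\sigma_3\sigma_1=0.
\end{align*}
All six coefficients are nonzero. Split the sum into minimal vanishing subsums, each of which has at least two terms. The ratio of any two of the six monomials has height at most $12s$. By Lemma \ref{theorem:BZ}, the ratio of two monomials in the same subsum lies in a set of size $O(1)$ that does not depend on $a$.

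Either one of these ratios is some $\sigma_j$ or $\sigma_j/\sigma_k$ with $j\neq k$, or the subsums are the three pairs $\{\sigma_1,\sigma_2\sigma_3\}$, $\{\sigma_2,\sigma_3\sigma_1\}$, $\{\sigma_3,\sigma_1\sigma_2\}$. In the latter case $\sigma_1^2$ is a product of two of the ratios. Prescribing $\sigma_j$ or $\sigma_j/\sigma_k$ confines $a$ to a curve of degree at most two. So $A_2$ is covered by $O(1)$ such curves, which contradicts Lemma \ref{theorem:spread}. Hence $s>\gamma/12$.
\qed

\section{Bounding close pairs}\label{section:bounding}

In this section $A\subseteq Q$ is a set for which $\eta(A)$ is below a sufficiently small absolute constant, and which itself has the two properties of $A_1$ in Proposition \ref{theorem:normalise}, for some coordinate system and some $H\geq1$.

Let $K$ be a number field containing the coordinates. For each place $v$ of $K$, let $|\cdot|_v$ extend the usual real or $p$-adic absolute value on $\mathbb{Q}$. \emph{Every sum over $v$ carries the weights $[K_v:\mathbb{Q}_v]/[K:\mathbb{Q}]$, which we omit from the notation.} Let $e_v$ be $1$ if $v$ is archimedean and $0$ otherwise. Then $\sum_ve_v=1$, and for $\xi\in K^\times$ we have
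$$\sum_v\log|\xi|_v=0,\qquad\sum_v\big|\log|\xi|_v\big|=2h(\xi).$$
The first of these identities is the product formula.

At the place $v$, define the \emph{depths}
$$d_x(a,b)=-\log|x_a-x_b|_v,\qquad d_y(a,b)=-\log|y_a-y_b|_v,$$
which are $+\infty$ if $a=b$. Put also
\begin{align*}
\rho_v(a)&=(\log|x_a|_v)^++(\log|y_a|_v)^+,\\
m_v&=e_v+\E_{a\neq b\in A}\big(|d_x(a,b)|+|d_y(a,b)|\big),\qquad\Theta_v=\delta^{-12}m_v.
\end{align*}
Only finitely many $m_v$ are nonzero. For distinct $a,b\in A$ the height bound gives
\begin{equation}\label{eq:heights}
\sum_v\big(|d_x(a,b)|+|d_y(a,b)|\big)\ll H,\qquad\sum_v\rho_v(a)\leq H,\qquad\sum_vm_v\ll H.
\end{equation}

For $a\neq b$ we measure unusual closeness in one coordinate by
$$w_x(a,b)=\sum_v(d_x(a,b)-\Theta_v)^+,$$
and define $w_y$ likewise. To measure closeness in both, let $g_v(a,b)$ equal $\min\{d_x(a,b),d_y(a,b)\}$ if this exceeds $\delta^{-10}m_v$, and zero otherwise. We set $w_x$, $w_y$ and $g_v$ equal to zero when $a=b$. The two results of this section say that the first kind of closeness is common and the second is rare.

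\begin{proposition}\label{theorem:one}
$\E_{a,b\in A}\big(w_x(a,b)+w_y(a,b)\big)\gg H$.
\end{proposition}

\begin{proposition}\label{theorem:both}
$\E_{a,b\in A}\sum_vg_v(a,b)\ll\delta H$.
\end{proposition}

\subsection{Lemmata}

\begin{lemma}\label{theorem:mass}
If $t>0$ and all distinct points $a,b$ of $S\subseteq A$ have $d_x(a,b)\geq t$ at $v$, then $|S|\leq1+|A|\sqrt{m_v/t}$. If also $t\geq2e_v$, then for each $b\in A$ at most $1+|A|\sqrt{2m_v/t}$ points $a\in A$ have $d_x(a,b)\geq t$.
\end{lemma}

\begin{proof}
The definition of $m_v$ gives $|S|(|S|-1)t\leq|A|^2m_v$. For the second claim, any two of the points in question have depth at least $t-e_v\log2\geq t/2$.
\end{proof}

Next we smooth the logarithm by replacing points with small circles, as in Favre and Rivera-Letelier \cite{FRL}. Consider symbols $X=(\xi,r)$ and $X'=(\xi',r')$ with $\xi,\xi'\in K$ and $r,r'>0$. If $v$ is non-archimedean, put
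$$G_v(X,X')=\log\max\{|\xi-\xi'|_v,r,r'\}.$$
If $v$ is archimedean, use it to embed $K$ in $\mathbb{C}$, and let $G_v(X,X')$ be the mean of $\log|z-z'|$ over the circles $|z-\xi|=r$ and $|z'-\xi'|=r'$. Extend $G_v$ bilinearly to finite real combinations of symbols.

\begin{lemma}\label{theorem:kernel}
Suppose that $r\leq r'$. Then:
\begin{enumerate}
\item $G_v(f,f)\leq0$ for any combination $f$ whose coefficients sum to zero.
\item $G_v(X,X')\geq\log|\xi-\xi'|_v$. Either equality holds, or $G_v(X,X')\leq\log r'+e_v\log4$.
\item $G_v(X,X')$ differs from $\log\max\{|\xi-\xi'|_v,r'\}$ by at most $e_vr/r'$, and equals it when $\xi=\xi'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $v$ be non-archimedean. Only the first claim needs proof. For each real $t$, the condition $G_v(X,X')\leq t$ is an equivalence relation on the symbols of radius at most $e^t$. Writing $f(J)$ for the total coefficient of a class $J$, we have $G_v(f,f)=-\int_{\mathbb{R}}\sum_Jf(J)^2\,dt$.

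Let $v$ be archimedean. The first claim is the classical positivity of logarithmic energy for signed measures of total mass zero \cite[Lemma I.1.8]{ST}. The mean of $\log|z-z'|$ over the second circle is $\log\max\{|z-\xi'|,r'\}$. This is a $1/r'$-Lipschitz function of $z$, constant on the disc $|z-\xi'|\leq r'$, which gives the third claim. It is also at least $\log|z-\xi'|$, and averaging over the first circle gives $G_v(X,X')\geq\log|\xi-\xi'|$, with equality if $|\xi-\xi'|\geq2r'$. Otherwise $|z-z'|\leq4r'$ throughout.
\end{proof}

Write $[t]_\Lambda$ for the point of $[-\Lambda,\Lambda]$ nearest to $t$, with $[+\infty]_\Lambda=\Lambda$. The next lemma shows that if $w_x$ is small then large subsets of $A$ are distributed like $A$.

\begin{lemma}\label{theorem:sieve}
Let $F\subseteq A$ with $|F|\geq T$. Let $\Lambda_v\geq0$ be finitely supported with $\sum_v\Lambda_v\leq H/\delta$, and put
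$$\Delta_v=\max_{c\in A}\left|\E_{a\in F}[d_x(a,c)]_{\Lambda_v}-\E_{a\in A}[d_x(a,c)]_{\Lambda_v}\right|.$$
Then for $0<\theta\leq1$ we have
$$\sum_v\Delta_v\ll\theta\sum_v\Lambda_v+\theta^{-1}\big(\E_{a\in F,\,b\in A}\,w_x(a,b)+\delta H\big).$$
The same holds with $y$ in place of $x$.
\end{lemma}

\begin{proof}
Let $\phi=1_F/|F|-1_A/|A|$. At the place $v$, put $X_a=(x_a,\exp(-\Lambda_v-2\Theta_v))$ and $f_v=\sum_a\phi(a)X_a$. For $a\neq b$, the second part of Lemma \ref{theorem:kernel} gives
$$0\leq G_v(X_a,X_b)+d_x(a,b)\leq(d_x(a,b)-\Theta_v)^+,$$
since $\Theta_v\geq e_v\log 4$. The product formula then gives
$$0\leq\sum_vG_v(X_a,X_b)\leq w_x(a,b).$$
On the diagonal, $G_v(X_a,X_a)=-\Lambda_v-2\Theta_v$. Moreover
$$\sum_a\phi(a)^2\leq\frac1T,\qquad-\phi(a)\phi(b)\leq\frac{1_F(a)+1_F(b)}{|F||A|}.$$
It follows that
\begin{equation}\label{eq:energy}
-\sum_vG_v(f_v,f_v)\leq2\,\E_{a\in F,\,b\in A}\,w_x(a,b)+O(\delta H).
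\end{equation}

Let $c$ attain the maximum in $\Delta_v$, and put $f'_v=(x_c,e^{-\Lambda_v})-(x_c,e^{\Lambda_v})$. For $u\geq0$ we have
$$\log\max\{u,e^{-\Lambda}\}-\log\max\{u,e^{\Lambda}\}=-[-\log u]_\Lambda-\Lambda.$$
So the third part of Lemma \ref{theorem:kernel} gives
$$G_v(f'_v,f'_v)=-2\Lambda_v,\qquad|G_v(f_v,f'_v)|=\Delta_v+O(\delta e_v).$$
Applying the first part to $f_v\pm\theta f'_v$, we obtain
$$2\theta\,|G_v(f_v,f'_v)|\leq-G_v(f_v,f_v)+2\theta^2\Lambda_v.$$
Summing over $v$ and using (\ref{eq:energy}) finishes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{theorem:one}}

Let $L$ be a large absolute constant, to be chosen at the end. Until then implied constants are independent of $L$. For $S\subseteq A$ write
$$I_v(S,\Lambda)=\E_{a,b\in S}\big([d_x(a,b)]_\Lambda-[d_y(a,b)]_\Lambda\big),$$
and put $c_v=I_v(A,L^2m_v)$. Pairs with $a=b$ contribute zero, so $|c_v|\leq m_v$.

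For $l\in\B(A)$ put $u_v(l)=-\log|\alpha_l|_v$. By (\ref{eq:line}) and (\ref{eq:heights}) we have $\sum_v|u_v(l)|\ll H$. Suppose that $l$ is rich. We shall compare $u_v=u_v(l)$ with $c_v$, which does not depend on $l$. Let $F$ be the set of points occurring in pairs from $A$ with bisector $l$. Then $|F|=\mu_A(l)\geq T$, and reflection in $l$ permutes $F$. Put
$$\Lambda_v=L|u_v|+L^2m_v,$$
so that $\sum_v\Lambda_v\ll L^2H$. We make the comparison in three steps.

First, choose $a,a'\in F$ independently and uniformly, and let $b,b'$ be their reflections, which are also independent and uniform in $F$. If $a\neq a'$ then (\ref{eq:ratio}) gives $d_x(a,a')-d_y(b,b')=u_v$. The quantity
$$[d_x(a,a')]_{\Lambda_v}-[d_y(b,b')]_{\Lambda_v}$$
therefore lies between $0$ and $u_v$. It equals $u_v$ unless one of the two depths exceeds $\Lambda_v\geq L|u_v|$ in absolute value. In every case it differs from $u_v$ by at most $(|d_x(a,a')|+|d_y(b,b')|)/L$. The event $a=a'$ has probability at most $1/T$ and gives an error of $|u_v|$. So by (\ref{eq:heights}),
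$$\sum_v|u_v-I_v(F,\Lambda_v)|\ll H/L+\delta H.$$

Second, replace $F$ by $A$ in $I_v(F,\Lambda_v)$, one variable at a time. Write $w=w_x+w_y$. Lemma \ref{theorem:sieve} with $\theta=L^{-3}$ gives
$$\sum_v|I_v(F,\Lambda_v)-I_v(A,\Lambda_v)|\ll H/L+L^3\big(\E_{a\in F,\,b\in A}\,w(a,b)+\delta H\big).$$

Third, lower the truncation level from $\Lambda_v$ to $L^2m_v$. This affects only pairs $a\neq b$ with $|d_x(a,b)|+|d_y(a,b)|>L^2m_v$. By Markov's inequality these form a proportion at most $L^{-2}$ of all pairs, and the term for each changes by at most $2L|u_v|$. Hence
$$\sum_v|I_v(A,\Lambda_v)-c_v|\ll H/L.$$

Now let $l$ be the bisector of a uniformly random pair of distinct points of $A$. Given $l$, the first point of the pair is uniform in the associated set $F$, while unconditionally it is uniform in $A$. The probability that $l$ is not rich is at most $\eta(A)$, and in that case we use the trivial bound $\sum_v|u_v(l)-c_v|\ll H$. Altogether,
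\begin{equation}\label{eq:upper}
\E_l\sum_v|u_v(l)-c_v|\ll\big(L^{-1}+\eta(A)+L^3\delta\big)H+L^3\,\E_{a,b\in A}\,w(a,b).
\end{equation}

On the other hand, let $l'$ be an independent copy of $l$. The triangle inequality and the second property in Proposition \ref{theorem:normalise} give
$$\E_l\sum_v|u_v(l)-c_v|\geq\tfrac12\,\E_{l,l'}\sum_v|u_v(l)-u_v(l')|=\E_{l,l'}\,h(\alpha_l/\alpha_{l'})\gg H.$$
If we take $L$ large, and then $\eta(A)$ and $\delta$ small, the last term of (\ref{eq:upper}) must be $\gg H$.
\qed

\subsection{Proof of Proposition \ref{theorem:both}}

We use an interpolation determinant in the manner of Bombieri and Pila \cite{BP}. Put $D=1/\delta$ and $k=D^2$. Choose $p_1,\dots,p_k\in A$ independently and uniformly. Let $V$ be the determinant whose $j$th row lists the values at $p_j$ of the $k$ monomials $x^ry^s$ with $0\leq r,s<D$.

The span of the first $j-1$ rows is annihilated by some nonzero linear form. If the $j$th row lies in this span then $p_j$ lies on the corresponding curve, which has degree at most $2/\delta$. By Lemma \ref{theorem:spread}, the probability that $V=0$ is therefore at most $k\delta^3=\delta$.

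At the place $v$, the entries of row $j$ have absolute value at most $\exp(D\rho_v(p_j))$. If $g_v(p_i,p_j)>0$ then the entries of the difference of rows $i$ and $j$ have absolute value at most
$$(2D)^{e_v}\exp\big(D\rho_v(p_i)+D\rho_v(p_j)-g_v(p_i,p_j)\big).$$
Put $g_v^*=\max_{i<j}g_v(p_i,p_j)$. Expanding $V$, after one row subtraction if $g_v^*>0$, gives
$$\log|V|_v\leq2D\sum_j\rho_v(p_j)+e_v\log(2D\cdot k!)-g_v^*.$$
If $V\neq0$ then the product formula yields $\sum_vg_v^*\ll DkH=\delta k^2H$. If $V=0$ then (\ref{eq:heights}) still gives $\sum_vg_v^*\ll k^2H$. Therefore
\begin{equation}\label{eq:max}
\E\sum_vg_v^*\ll\delta k^2H.
\end{equation}

If $m_v=0$ then $g_v$ vanishes identically, so suppose that $m_v>0$. Fix $i<j$ and condition on $p_i$ and $p_j$. Every other pair of indices involves a point that is still random. By Lemma \ref{theorem:mass} with $t=\delta^{-10}m_v$, and since $|A|>T$, such a pair has $g_v>0$ with probability $O(\delta^5)$. As $k^2\delta^5=\delta$, with conditional probability at least $1/2$ no other pair has $g_v>0$. The events that $(i,j)$ is the only pair with $g_v>0$ are disjoint, and so
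$$\E\,g_v^*\geq\frac12\binom k2\E_{a,b\in A}\,g_v(a,b).$$
Comparison with (\ref{eq:max}) gives the proposition.
\qed

\section{Proving Theorems \ref{theorem:beck} and \ref{theorem:general}}\label{section:proofs}

\subsection{Proof of Proposition \ref{theorem:refine2}}

Apply Proposition \ref{theorem:normalise} and replace $A$ by $A_1$. This multiplies $\eta(A)$ by at most $5$. So for small $\eta_0$ we are in the setting of Section \ref{section:bounding}. By Proposition \ref{theorem:one}, after interchanging $x$ and $y$ if necessary, we have $\E_{a,b\in A}\,w_x(a,b)\gg H$.

For a place $v$ with $m_v>0$ and a real number $t>\Theta_v$, form the graph on $A$ that joins $a$ to $b$ when $d_x(a,b)\geq t$. Call its connected components the \emph{clusters} at $(v,t)$. The triangle inequality, which is ultrametric when $e_v=0$, shows that two points in the same cluster satisfy
\begin{equation}\label{eq:cluster}
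d_x(a,b)\geq t-e_v\log n\geq t/2.
\end{equation}
By Lemma \ref{theorem:mass}, every cluster has at most $\delta|A|$ points.

Write $\int$ for the operation $\sum_{v:\,m_v>0}\int_{\Theta_v}^\infty dt$, and measure sets of $(v,t)$ accordingly. For $a\neq b$, the set of $(v,t)$ at which $a$ and $b$ share a cluster has measure at least $w_x(a,b)$. By (\ref{eq:heights}) and (\ref{eq:cluster}) it has measure $O(H)$. Summing over clusters $S$, we deduce that
\begin{equation}\label{eq:pairs}
\int\sum_S|S|(|S|-1)\gg H|A|^2,\qquad\int\sum_SN(S)\ll HN(A).
\end{equation}

It remains to count bisectors within clusters. Call a pair $(a,b)$ of distinct points of one cluster \emph{regular} at $(v,t)$ if
$$t\leq d_x(a,b)-d_y(a,b)^+-\rho_v(b)-e_v,$$
and \emph{irregular} otherwise. If $(a,b)$ is regular with bisector $l$, then (\ref{eq:line}) gives
$$-\log|\alpha_l|_v\geq t,\qquad|x_a-\beta_l|_v=|\alpha_l|_v|y_b|_v\leq\exp(-t-e_v).$$
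The first inequality shows that $l$ is the bisector of a regular pair only for a set of $(v,t)$ of measure $O(H)$. The second shows that two regular pairs $(a,b)$ and $(a',b')$ with bisector $l$ have $d_x(a,a')\geq t$, and so lie in the same cluster.

If $l$ is the bisector of a regular pair in $S$, we bound $\min\{\mu_S(l),T\}$ by $\min\{\mu_A(l),T\}$. If not, we bound it by the number of irregular pairs in $S$ with bisector $l$. Thus
\begin{equation}\label{eq:bisectors}
\int\sum_S\sum_l\min\{\mu_S(l),T\}\ll H\sum_l\min\{\mu_A(l),T\}+\int\#\{\text{irregular pairs}\}.
\end{equation}

Fix $v$ and a pair $(a,b)$. By (\ref{eq:cluster}) the pair is never irregular at $v$ unless $d_x(a,b)>\Theta_v/2$. In that case the values of $t$ for which it is irregular lie in an interval of length at most
\begin{align*}
&\min\{d_x(a,b),d_y(a,b)^+\}+\rho_v(b)+e_v(1+\log n)\\
&\qquad\leq g_v(a,b)+\delta^{-10}m_v+\rho_v(b)+2e_v\log n.
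\end{align*}
For a random pair of distinct points, the event $d_x(a,b)>\Theta_v/2$ has probability at most $2\delta^{12}$ by Markov's inequality. Conditionally on $b$ it has probability $O(\delta^6)$ by Lemma \ref{theorem:mass}. Using Proposition \ref{theorem:both} and (\ref{eq:heights}), we find that
$$\int\#\{\text{irregular pairs}\}\ll\big(\delta H+\delta^2H+\delta^6H+\delta^{12}\log n\big)|A|^2\ll\delta H|A|^2.$$

Together with (\ref{eq:pairs}) and (\ref{eq:bisectors}), this gives
$$\int\sum_Sc(S)\ll H\big(c(A)+\delta|A|^2\big)\ll(\eta(A)+\delta)\int\sum_S|S|(|S|-1).$$
The last integral is positive and finite, and single points contribute nothing to either side. So some cluster $S$ with $|S|\geq2$ has $\eta(S)\ll\eta(A)+\delta$.
\qed

\subsection{Proof of Theorem \ref{theorem:general}}

Let $\eta_0$ and $C_1$ be as in Proposition \ref{theorem:refine2}. Put $C_0=1+2\log(2C_1)$, and take
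$$\delta^{-1}=\left\lceil e^{C_0\sqrt{\log n}}\right\rceil,\qquad s=\left\lceil\sqrt{\log n}\right\rceil.$$
For large $n$ this value of $\delta$ is admissible, and $(2C_1)^s\delta\leq\eta_0$. If the first alternative of Proposition \ref{theorem:refine1} holds then we are done. Otherwise take the set $Q$ that it provides, and suppose that $|\B(P)|\leq\delta^{34}n^2$. Then
$$c(Q)\leq T|\B(P)|+\delta^{-24}N(Q)\ll\delta^2n^2,$$
so that $\eta(Q)\leq\delta$.

Repeated use of Proposition \ref{theorem:refine2} now produces sets $Q=S_0\supseteq S_1\supseteq\dots\supseteq S_s$ with
$$2\leq|S_j|\leq\delta^jn,\qquad\eta(S_j)\leq(2C_1)^j\delta\leq\eta_0.$$
This is impossible, because $\delta^sn\leq1$. Hence $|\B(P)|>\delta^{34}n^2$. In either case $|\B(P)|\gg\delta^{64}mn$, which proves the theorem.
\qed

\subsection{Proof of Theorem \ref{theorem:beck}}

If no line or circle contains $n/2$ points of $P$, apply Theorem \ref{theorem:general} with $m=\lceil n/2\rceil$ and enlarge $C$ to absorb the factor of two.
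\qed

\end{document}
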